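# Spatial random permutations with cycle weights in dimension one: the localization length and the scaling limit of the cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random permutations of $\{1,\dots,n\}$ in which each cycle has weight $\theta$ and each jump of length $z$ has weight $\exp(-|z/W|^p)$, with $1<p<\infty$. We prove the conjecture that the cycles are exponentially localized on the scale $W^2$, and we find the localization length with its exact constant. We also identify the scaling limit. When space is measured on the scale $W^2$ and read as time, the cycles converge to the alleles of the stationary Fleming–Viot process with mutation parameter $\theta$. This describes the crossover between the Poisson–Dirichlet regime and the localized regime.

## 1. Introduction

This paper determines the asymptotic cycle structure of weighted random permutations of an interval when long jumps are penalized. Such measures go back to Feynman's description of the Bose gas, and they are also studied as a classical counterpart of random band matrices.

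**Definition 1.1.** Let $1<p<\infty$, $\theta>0$ and $W\ge1$, and put $w(z)=\exp(-|z/W|^p)$. For $\pi\in S_n$ with $K(\pi)$ cycles, set
$$
\mathbb P[\pi]=\frac1{Z_n}\,\theta^{K(\pi)}\prod_{x=1}^n w(\pi(x)-x),
$$
where $Z_n$ is a normalization constant. We write $\mathcal C(x)$ for the cycle containing $x$, and
$$
L=\frac{\Gamma(3/p)}{2\,\Gamma(1/p)}\,W^2 .
$$

For $W=\infty$ this is the Ewens measure [8]. Its cycles induce on any $j$ points the *Ewens partition*, which gives a set partition with block sizes $j_1,\dots,j_r$ the probability
$$
\frac{\theta^r\,(j_1-1)!\cdots(j_r-1)!}{\theta(\theta+1)\cdots(\theta+j-1)} .\tag{1.1}
$$
The ordered cycle lengths, divided by $n$, converge to the Poisson–Dirichlet law $\mathrm{PD}(\theta)$; see [1].

Nikeghbali and Zeindler [12] extended the limit theorems for the cycle counts and for $K$ to general cycle weights. They also treated spatial permutations whose points are averaged over a fixed box. Growing boxes were treated by Betz and Ueltschi [2] and by Elboim and Peled [6]. These works rely on a product formula over the cycles, and no such formula is available when the points are fixed on a lattice.

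For fixed points in dimension one and $\theta=1$, Biskup and Richthammer [3] classified the Gibbs measures. Fyodorov and Muirhead [9] developed the analogy with band matrices, which leads to the conjecture that cycles are localized on the scale $W^2$. This order of magnitude was established for two models with a special exact structure: the Mallows model, by Gladkich and Peled [10], and the case $p=1$, by Zhong [15]. Recently Drogin and Hernández [4] proved exponential localization on the scale $W^3$ and stated the scale $W^2$ as a conjecture.

We prove this conjecture for all $1<p<\infty$ and all $\theta>0$, with the optimal constant. For each $\delta>0$ and all large $W$,
$$
\mathbb P\Big[\max_{y\in\mathcal C(x)}|y-x|>r\Big]\le 4\,e^{-(1-\delta)\theta r/L}\qquad\text{for all } n,\ x,\ r .\tag{1.2}
$$
We also compute the limit of the partition that the cycles induce on finitely many points at distances of order $L$. It is the allelic partition of a sample taken at different times from a stationary population, with space in the role of time. For two points away from the boundary this gives
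$$
\mathbb P[y\in\mathcal C(x)]\longrightarrow\frac{e^{-\theta t}}{1+\theta}\qquad\text{if } |x-y|/L\to t .\tag{1.3}
$$
The endpoint cases $p=1$ and $p=\infty$ are not covered.

Our approach is to condition on most of the permutation, so that what remains is a weighted decomposition of a directed multigraph into circuits. We uncover this decomposition from left to right. The arcs through marked points then merge and close at rates given by a Green function, and they behave like the lineages of Kingman's coalescent [11].

Several ingredients have precedents. The conditioning uses auxiliary variables in the manner of Edwards and Sokal [5]. Following open arcs along the line is the method of [10]. Exchanging two crossing jumps is a standard device, used for instance in [3]. The link between paths with prescribed local times and the diffusions of population genetics goes back to Warren and Yor [14].

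The paper is organized as follows:

- Section 2 collects facts on circuits, estimates the jumps and constructs the multigraph.
- Section 3 computes the merging and closing probabilities in one block.
- Section 4 contains the limit theorem for the cycles.
- Section 5 proves (1.2) and shows that its constant is optimal.
- Section 6 gives some examples.

Constants $c,C>0$ may depend on $p$, $\theta$ and the number $k$ of marked points. We always take $W$ large. The notation $o(1)$ refers to $W\to\infty$ and is uniform in $n$ and in all conditionings. We put $\Theta=\max(\theta,1/\theta)$.

## 2. Combinatorics and estimates for the jumps

### 2.1. Combinatorics of circuits

**Definition 2.1.** A finite directed multigraph $G$, possibly with loops, is *balanced* if each vertex $v$ has the same number $d(v)$ of incoming and outgoing edges. A *pairing* is a choice, at each vertex, of a bijection from the incoming to the outgoing edges. It gives every edge a successor and so splits the edges into *circuits*. We put
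$$
Z(G)=\sum_{\text{pairings}}\theta^{\#\text{circuits}}
$$
and write $\mathbf P_G$ for the associated probability measure.

To *fix* the successor $f$ of $e$ means to replace $e$ and $f$ by one edge $ef$ if $f\ne e$, and to delete the loop $e$ if $f=e$.

**Lemma 2.2.** *Let $G$ be balanced.*

1. *Given the successor of an edge, the rest of the pairing has law $\mathbf P_{G'}$, where $G'$ is obtained by fixing that successor.*
2. *The probabilities of two possible successors of an edge differ by a factor at most $\Theta$, and the same holds for predecessors. A loop is exactly $\theta$ times as likely to be its own successor as to have any other given successor.*
3. *Let $G'$ be obtained by exchanging the heads of two edges, and let $\rho$ be the $\mathbf P_G$-probability that these edges lie on the same circuit. Then $Z(G')/Z(G)=\theta\rho+\theta^{-1}(1-\rho)$.*
4. *Condition on the pairings at all vertices except $v$. The edges on circuits through $v$ then form $d(v)$ excursions from $v$, and the circuits induce the partition (1.1) on any $j$ distinct excursions.*

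*Proof.* Statement (1) follows from the definition. Exchanging the successors of two edges splits their circuit if they lie on the same one, and merges their circuits otherwise. This gives (3) and the first part of (2).

For a loop, all choices of successor produce the same multigraph, and only the choice $f=e$ completes a circuit. This gives the second part of (2). In (4), the pairing at $v$ is a permutation of the excursions with the Ewens distribution. ∎

### 2.2. Estimates for the jumps

We use three scales. Let $\varepsilon=1/2000$, and choose integers $b\mid N\mid\ell$ with
$$
b\sim W^{0.9},\qquad N\sim W^{1-\varepsilon},\qquad \ell\sim W^{1.01}.
$$
The intervals $(jb,(j+1)b]$ are called *cells*. The analogous intervals of length $N$ are *hubs*, and those of length $\ell$ are *blocks*. When we speak of positions and distances, a cell or hub is identified with its right endpoint.

For a block $Q$, let $Q^i$ be the union of $Q$ with $i$ further blocks on each side. We only consider blocks with $Q^3\subset[1,n]$.

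A *jump* is a pair $(x,\pi(x))$, and its *span* is the real interval between these two points. A jump is *long* if its length exceeds
$$
\Lambda=W(C_0\log W)^{1/p},
$$
where $C_0$ is a large constant. Since $p>1$, we have $\Lambda/W=o(\log W)$. Let $\mathcal S_Q$ be the event that no long jump has a span meeting $Q^3$.

**Lemma 2.3.** *For any set $S$ of blocks, the probability that $\mathcal S_Q$ fails for all $Q\in S$ is at most $W^{-99|S|}$.*

*Proof.* Let $(x_j,y_j)$ be long pairs with disjoint spans and lengths $D_j$. We first show that
$$
\mathbb P[\pi(x_j)=y_j\text{ for all }j]\le\prod_j\Theta\,e^{-(1-2^{1-p})(D_j/W)^p}.\tag{2.1}
$$
Consider one pair $(x,y)$, say with $x<y$. Let $D$ be its length and $t$ its midpoint. A permutation has equally many jumps across $t$ in each direction. So there is a jump $(x',y')$ with $y'\le t<x'$, and we take the one with the smallest $x'$. It is none of the prescribed pairs.

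Replace these two jumps by $(x,y')$ and $(x',y)$. We have
$$
|y'-x|^p+|y-x'|^p\le 2(D/2)^p+(t-y')^p+(x'-t)^p\le 2^{1-p}D^p+(x'-y')^p .
$$
The weight is therefore multiplied by at least $\Theta^{-1}e^{(1-2^{1-p})(D/W)^p}$. For given $(x,y)$ the map is injective, and it preserves the other prescribed jumps. Induction gives (2.1).

Now suppose that $\mathcal S_Q$ fails for all $Q\in S$. Among the long jumps whose spans meet $\bigcup_{Q\in S} Q^3$, Vitali's lemma selects some with disjoint spans whose threefold dilations cover all these spans. Their lengths satisfy $\sum_j(9+3D_j/\ell)\ge|S|$. By (2.1), the probability in question is at most
$$
W^{-100|S|}\exp\Big(|S|\sum_{D>\Lambda}2(D+7\ell+1)\,\Theta\,W^{900+300D/\ell}\,e^{-(1-2^{1-p})(D/W)^p}\Big).
$$
The sum over $D$ is at most $1$ if $C_0$ is large. ∎

Let $\bar w=w/\sum_{z\in\mathbb Z}w(z)$. This is a symmetric probability distribution with variance $(2+o(1))L$. For sets $U,V$ put
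$$
m(U,V)=\#\{x\in U:\pi(x)\in V\},\qquad \mu(U,V)=\sum_{x\in U,\,y\in V}\bar w(y-x).
$$
Let $\mathcal R_Q$ be the event that $|m(U,V)-\mu(U,V)|\le W^{0.998}$ for all hubs $U,V\subset Q^1$.

**Lemma 2.4.** *Let $I=Q^3$, and let $\mathcal F_I$ be generated by the jumps that do not have both ends in $I$. Then $\mathbb P[\mathcal S_Q\setminus\mathcal R_Q\mid\mathcal F_I]\le e^{-W^{0.9}}$.*

*Proof.* **Step 1: the law of the counts.** Given $\mathcal F_I$, it remains to choose a bijection $X\to Y$ between two known subsets of $I$. For cells $i,j\subset I$, write $m_{ij}$ and $\mu_{ij}$ for the quantities defined above.

Call a pair of cells in $I$ *near* if their distance is at most $5\Lambda$. There are at most $W^{0.23}$ near pairs. On each of them $W^{-C}\le\mu_{ij}\le b$, and $\log w(y-x)$ varies by at most $W^{-0.1+o(1)}$.

Call a matrix of nonnegative integers *admissible* if it vanishes outside the near pairs and has row sums $|X\cap i|$ and column sums $|Y\cap j|$. The number of bijections with these counts is
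$$
\prod_i|X\cap i|!\,\prod_j|Y\cap j|!\Big/\prod_{i,j}m_{ij}!\,.
$$

To control the factor $\theta^K$, take one such bijection and permute the points of $X\cap i$ uniformly, for one cell $i$ after another. Consider the cycles that meet $X\cap i$ but meet $X$ in no later cell. Given the earlier steps, their number is bounded by the number of cycles of a uniform permutation of $X\cap i$. Each step therefore multiplies the average of $\theta^K$ by a factor in $[W^{-C},W^C]$. The cycles avoiding $X$ are already known.

Put
$$
\phi_{ij}(a)=a\log(a/\mu_{ij})-a+\mu_{ij},\qquad H(m)=\sum_{\text{near pairs}}\phi_{ij}(m_{ij}).
$$
By Stirling's formula, the conditional probability of an admissible $m$ is an $\mathcal F_I$-measurable constant times $\exp(-H(m)+O(W^{0.91+o(1)}))$. There are at most $(b+1)^{W^{0.23}}$ admissible matrices. So, outside an event of conditional probability $e^{-W^{0.9}}$, the event $\mathcal S_Q$ implies
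$$
H(m)\le\min_{m'\text{ admissible}}H(m')+W^{0.92}.\tag{2.2}
$$
We now show that $\mathcal S_Q$ and (2.2) imply $\mathcal R_Q$.

**Step 2: a competitor.** Let $\mu^\circ$ be obtained from $\mu$ by moving the mass of all pairs of cells at distance more than $2\Lambda$ to the diagonal. It is symmetric, has row sums $b$, and differs from $\mu$ by at most $W^{-10}$ in each row.

For a multiple $s$ of $b$, let $E_s$ be the sum of $|m_{ij}-\mu^\circ_{ij}|$ over the pairs of cells on opposite sides of $s$. Take two such points $s<s'$ in $I$, at distance at least $\ell$ from each other and at least $5\Lambda$ from the ends of $I$. Put $J=(s,s']$ and
$$
m'_{ij}=\begin{cases}\mu^\circ_{ij}&\text{if both cells lie in }J,\\ \min(m_{ij},\mu^\circ_{ij})&\text{if exactly one does},\\ m_{ij}&\text{otherwise.}\end{cases}
$$
The row and column sums of $m'$ fall short of those of $m$ only within distance $2\Lambda$ of $s$ and $s'$.

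Both $m$ and $\mu^\circ$ carry equal mass across $s$ in the two directions. Hence the total row deficit near $s$ equals the total column deficit near $s$, and it is at most $E_s$. The same holds at $s'$. We can therefore fill the deficits using near pairs. By the integrality of transportation polytopes, we can then round each entry up or down to obtain an admissible matrix.

On $[0,b]$ we have $|\phi_{ij}(a)-\phi_{ij}(a')|\le C(|a-a'|+1)\log W$. So (2.2) yields
$$
H_J:=\sum_{\text{near pairs in }J}\phi_{ij}(m_{ij})\le C(E_s+E_{s'})\log W+2W^{0.92}.\tag{2.3}
$$

**Step 3: two applications of (2.3).** Since $\phi_{ij}(a)\ge(\sqrt a-\sqrt{\mu_{ij}})^2$, any set $\mathcal A$ of near pairs in $J$ satisfies
$$
\sum_{\mathcal A}|m_{ij}-\mu_{ij}|\le\Big(2H_J\sum_{\mathcal A}(m_{ij}+\mu_{ij})\Big)^{1/2}.\tag{2.4}
$$
First take $s,s'$ as close to the ends of $I$ as allowed. We always have $E_s,E_{s'}\le C\Lambda$, so $H_J\le W^{1+o(1)}$. By (2.4), the sum of $|m_{ij}-\mu_{ij}|$ over all pairs in $J$ is at most $W^{1.005+o(1)}$.

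Each pair contributes to $O(\Lambda/b)$ of the numbers $E_s$, and a block contains $\ell/b$ possible values of $s$. So each of the two outer blocks of $Q^2$ contains an $s$ with $E_s\le W^{0.995+o(1)}$.

Applying (2.3) to these two points gives $H_J\le W^{0.995+o(1)}$ for an interval $J\supset Q^1$. Now (2.4), applied to the near pairs of cells in $U\times V$, gives $|m(U,V)-\mu(U,V)|\le W^{0.9975+o(1)}$. ∎

### 2.3. The multigraph of a permutation

For a hub $U$ put $\underline w(U,y)=\min_{x\in U}w(y-x)$. Given $\pi$, declare the sites *free* independently, a site $x\in U$ with probability $\underline w(U,\pi(x))/w(\pi(x)-x)$.

Let $\mathcal G$ be generated by the following data:

- the set of free sites;
- the images of the non-free sites;
- for each hub $U$, the set $Y_U$ of images of its free sites.

Given $\mathcal G$, it remains to choose a bijection from the free sites of each hub $U$ onto $Y_U$. The joint weight of the permutation and the free set depends on these bijections only through $\theta^K$.

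We define a $\mathcal G$-measurable multigraph $G$ on the hubs. For each $y\in Y_U$, follow $\pi$ from $y$ up to the first free site, which may be $y$ itself. If that site lies in the hub $V$, draw an edge from $U$ to $V$. We say that this edge *carries* the sites visited, including $y$ and the final free site.

The multigraph $G$ is balanced, and $d(U)\le N$. The remaining bijections form a pairing with law $\mathbf P_G$. Its circuits are the cycles of $\pi$ that contain a free site.

Let $m_G(U,V)$ be the number of edges from $U$ to $V$. The *hull* of an edge is the smallest interval containing its two hubs and the sites it carries. Put
$$
q=W^{-0.9\varepsilon},\qquad k_0=10^6,\qquad \Delta=3k_0\Lambda .
$$

**Definition 2.5.** A block $Q$ is *good* if the following two $\mathcal G$-measurable conditions hold, and *bad* otherwise.

- **(G1)** Every edge whose hull meets $Q^1$ has a hull of length at most $\Delta$. The same is true of the convex hull of every cycle without free sites.
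- **(G2)** $m_G(U,V)\ge(1-4q)\mu(U,V)-2W^{0.998}$ for all hubs $U,V\subset Q^1$.

We have $N^2/W\sim W^{0.999}$ and $\sum_Vm_G(U,V)\le N=\sum_V\mu(U,V)$. So (G2) implies, for hubs $U$ within distance $\ell/2$ of $Q$,
$$
m_G(U,V),\ m_G(V,U)\ge cN^2/W\quad\text{if }|U-V|\le2W,\tag{2.5}
$$
$$
\sum_V|m_G(U,V)-\mu(U,V)|\le10qN.\tag{2.6}
$$
In particular $cN\le d(U)\le N$ for these hubs.

**Proposition 2.6.** *For any set $S$ of blocks, $\mathbb P[\text{all blocks of }S\text{ are bad}]\le W^{-2|S|}$.*

*Proof.* Condition on a permutation in $\mathcal S_Q\cap\mathcal R_Q$. Each site of $Q^3$ is non-free with probability at most $W^{-\varepsilon+o(1)}\le q$. By a union bound and Chernoff's inequality, the following two statements hold with probability at least $1-W^{-99}$.

- There is no $x\in Q^2$ for which $x,\pi(x),\dots,\pi^{k_0-1}(x)$ are distinct and non-free.
- For all hubs $U,V\subset Q^1$, at most $4q\,m(U,V)+W^{1/2}$ jumps from $U$ to $V$ have a non-free end.

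The first statement gives (G1), because any edge or cycle concerned consists of at most $2k_0+1$ jumps, none of them long. The second gives (G2), because a jump with two free ends is an edge.

A bad block thus has one of three causes: $\mathcal S_Q$ fails, $\mathcal S_Q\setminus\mathcal R_Q$ occurs, or the choice of free sites fails. For $j$ blocks with disjoint sets $Q^3$, a given cause occurs in all of them with probability at most $W^{-99j}$. This follows from Lemma 2.3 for the first cause, from successive applications of Lemma 2.4 for the second, and from conditional independence for the third.

Choose $j\ge|S|/7$ such blocks in $S$. Some cause must occur in at least a third of them, and this has probability at most $3\cdot2^jW^{-33j}\le W^{-2|S|}$. ∎

## 3. Circuits in a good block

In this section we condition on $\mathcal G$ and consider a good block $Q=(t,t+\ell]$. Fix the pairings at all hubs to the left of $Q$ in an arbitrary way, and call the resulting balanced multigraph $G^t$.

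The edges of $G$ with both ends to the right of $t$ remain edges of $G^t$. By (G1), all other edges of $G^t$ have both ends in $(t,t+\Delta]$. So every edge of $G^t$ with an end in $Q$ has length at most $\Delta$.

### 3.1. The local Ewens property

**Lemma 3.1.** *Let $G'$ be obtained from $G^t$ by fixing at most $W^{0.1}$ successors. Let $v$ be a vertex within distance $\Delta$ of $Q$, and let $e_1,\dots,e_j$ be a bounded number of distinct edges of $G'$ whose heads are within distance $2\Delta$ of $v$. Then the partition that the circuits induce on these edges has law (1.1), up to $O(W^{-0.99})$ in total variation.*

*Proof.* By Lemma 2.2(4), it suffices to show that the edges lie on distinct excursions from $v$ with probability $1-O(W^{-0.99})$. If they do not, then for some $i$ the circuit followed backwards from $e_i$ traverses one of $e_1,\dots,e_j$ before reaching $v$.

Reveal this backward path one step at a time. Let $\mathcal U$ be the set of vertices within distance $2\Delta$ of $v$. Suppose that at most $W^{0.1}$ steps have been taken from vertices of $\mathcal U$. By Lemma 2.2(1)–(2), each available incoming edge at such a vertex is then chosen with probability between $c/N$ and $C/N$.

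By (2.5), a step from $\mathcal U$ moves towards $v$ by a distance between $W/2$ and $W$ with probability at least $c$, as long as $v$ is further away than $W$. Once $v$ is within distance $W$, a step reaches it with probability at least $cN/W$. From any vertex of $\mathcal U$, the path thus reaches $v$ in $O(\Delta/W)=o(\log W)$ steps with probability at least $W^{-\varepsilon-o(1)}$.

Consequently, the probability of taking more than $W^{0.005}$ steps from $\mathcal U$ before reaching $v$ is smaller than any power of $1/W$. Only steps from $\mathcal U$ can traverse one of $e_1,\dots,e_j$, and each does so with probability $O(1/N)$. Finally, $W^{0.005}/N\le W^{-0.99}$. ∎

### 3.2. The Green function

Consider the random walk on $G^t$ that chooses outgoing edges uniformly and stops on leaving $Q$. Let $g_v(u)$ be the expected number of visits to $u\in Q$ from the starting point $v\in Q$, divided by $d(u)$. This is the expected number of traversals of any given edge with tail $u$. We put $g_v(u)=0$ for $u\notin Q$.

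**Lemma 3.2.** *We have $g_v(u)\le C\ell/L$ for all $u,v\in Q$. If $u,v\in(t,t+\Delta]$, then $g_v(u)=(1+o(1))\ell/L$.*

*Proof.* Write $g=g_v$. For $u\in Q$,
$$
d(u)g(u)=\mathbf 1_{u=v}+\sum_{e:\ \mathrm{head}(e)=u}g(\mathrm{tail}(e)).\tag{3.1}
$$
Multiply by $g(u)$ and sum over $u$. Since $G^t$ is balanced, we get
$$
\mathcal E:=\sum_e\big(g(\mathrm{head}(e))-g(\mathrm{tail}(e))\big)^2=2g(v).
$$

Divide the vertices to the right of $t$ into consecutive groups of $\lfloor W/N\rfloor$. By (2.5) and the Cauchy–Schwarz inequality, the squared difference between the means of $g$ on adjacent groups is at most $C/W$ times the part of $\mathcal E$ supported on these groups. The squared difference between a value of $g$ and its group mean is at most $C/N$ times the corresponding part. Hence, for vertices within distance $\ell/3$ of $Q$,
$$
(g(u)-g(u'))^2\le C\Big(\frac1N+\frac{|u-u'|}{W^2}\Big)\mathcal E_{u,u'},\tag{3.2}
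$$
where $\mathcal E_{u,u'}$ is the part of $\mathcal E$ within distance $3W$ of the interval between $u$ and $u'$.

Take $u'$ just to the right of $Q$. Then $g(u)^2\le C(\ell/L)g(v)$. The case $u=v$ gives $g(v)\le C\ell/L$, and the first claim follows. We also obtain $\mathcal E\le C\ell/L$.

Now let $v\le t+\Delta$. Since $\sqrt{\mathcal E/N}=o(\ell/L)$, inequality (3.2) gives
$$
g(u)=\begin{cases}g(v)+o(\ell/L)&\text{if }u\le t+4\Delta,\\ o(\ell/L)&\text{if }u\ge t+\ell-4\Delta.\end{cases}\tag{3.3}
$$
Let $s$ be a multiple of $N$ in $[t+2\Delta,t+\ell]$. Summing (3.1) over $u\le s$ gives
$$
1=\sum_{U\le s<V}\big(m_G(U,V)g(U)-m_G(V,U)g(V)\big)=\sum_{\substack{U\le s<V\\V-U\le\Delta}}\mu(U,V)\big(g(U)-g(V)\big)+\mathrm{Err}_s .\tag{3.4}
$$

Both $m_G$ and $\mu$ carry equal mass across $s$ in the two directions. So we may subtract a constant from $g$ when estimating $\mathrm{Err}_s$. By (2.6) and (3.2),
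$$
|\mathrm{Err}_s|\le Cq\Delta\sqrt{\mathcal E_s/N},
$$
where $\mathcal E_s$ is the part of $\mathcal E$ within distance $2\Delta$ of $s$. The average of $\mathcal E_s$ over $s$ is at most $C(\Delta/\ell)\mathcal E=W^{-1+o(1)}$. The average of $|\mathrm{Err}_s|$ is therefore at most $qW^{\varepsilon/2+o(1)}=o(1)$.

Now sum (3.4) over the $(1+o(1))\ell/N$ values of $s$, and write $\mu_j=\mu(U,U+jN)$. For each $j$, the terms with $V-U=jN$ telescope. They leave $j^2$ values of $g$ near $t$, minus $j^2$ values near $t+\ell$. By (3.3),
$$
(1+o(1))\frac\ell N=\big(g(v)+o(\ell/L)\big)\sum_{1\le j\le\Delta/N}j^2\mu_j .
$$
The last sum is $(1+o(1))L/N$, because $\bar w$ has variance $(2+o(1))L$ and $N=o(W)$. Hence $g(v)=(1+o(1))\ell/L$, and (3.3) completes the proof. ∎

### 3.3. Merging and closing

Mark at most $k$ distinct edges of $G^t$. For marked edges $e,f$, let $A(e,f)$ be the event that the circuit of $e$ continues from $e$ to $f$ along unmarked edges, meeting only vertices of $Q$ on the way. The head of $e$ and the tail of $f$ count among these vertices. Thus $A(e,e)$ means that the circuit of $e$ closes in $Q$ without meeting another marked edge.

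**Proposition 3.3.** *Under $\mathbf P_{G^t}$ the following statements hold.*

1. *Each event $A(e,f)$ has probability $O(\ell/L)$.*
2. *If the head of $e$ and the tail of $f$ lie in $(t,t+\Delta]$, then*
$$
\mathbf P_{G^t}[A(e,f)]=(1+o(1))\,\frac\ell L\cdot\begin{cases}\theta&\text{if }e=f,\\1&\text{if }e\ne f.\end{cases}
$$
3. *The probability that two different events $A(e,f)$ occur is $o(\ell/L)$.*

*Proof.* Put $R=\lceil W^{0.03}\rceil$. Reveal successors one at a time along one or two paths starting with marked edges, for at most $2R+2$ steps in total. Suppose that the current concatenated edge $e^*$ arrives at $u\in Q$.

Let $f_1,f_2$ be outgoing edges of $u$ that have not been involved in any step. The multigraphs obtained by choosing $f_1$ or $f_2$ as successor differ by an exchange of the heads of two edges. These heads are within distance $2\Delta$ of each other. By Lemma 3.1, the two edges lie on the same circuit with probability $1/(1+\theta)+O(W^{-0.99})$. By Lemma 2.2(3), the ratio of the probabilities of the two choices is
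$$
\frac{\theta}{1+\theta}+\frac{\theta^{-1}\theta}{1+\theta}+O(W^{-0.99})=1+O(W^{-0.99}).
$$

At most two other outgoing edges are available, namely the concatenations created so far. Their probabilities are controlled by Lemma 2.2(2). It follows that
$$
\text{each edge not yet involved is chosen with probability }\ \frac{1+O(W^{-0.9})}{d(u)} .\tag{3.5}
$$
Closing $e^*$, when this is possible, is exactly $\theta$ times as likely. Any remaining choice is at most $\Theta$ times as likely.

Consider a path that leaves $e$, uses fewer than $R$ distinct unmarked edges, and then traverses $f$. By (3.5), its probability is $1+o(1)$ times its random walk probability, with an extra factor $\theta$ if $f=e$.

It remains to discard the other paths. By Lemma 3.2, the expected time that the walk spends in $Q$ is at most $C\ell^2/L\le CW^{0.02}$ from any starting point. So the walk takes $R$ steps without leaving $Q$ with probability at most $e^{-cW^{0.01}}$. By (3.5), the same bound holds, up to a factor $2$, for the circuit taking $R$ unmarked steps in $Q$.

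The sum of the random walk probabilities of all paths ending with $f$ is $g_{\mathrm{head}(e)}(\mathrm{tail}(f))$. The paths we have excluded are those that, before their last step, take $R$ steps, repeat an edge, or use a marked edge. The walk does one of these things with probability at most $e^{-cW^{0.01}}+CR^2/N=o(1)$. By the strong Markov property and Lemma 3.2, the excluded paths contribute $o(\ell/L)$.

Lemma 3.2 now gives (1) and (2). For (3), reveal the two paths one after the other. The same comparison gives the bound $C(\ell/L)^2+Ce^{-cW^{0.01}}$. ∎

## 4. Limit theorem for the cycles

**Definition 4.1.** Let $t_1\le\dots\le t_k$. Consider the following Markov chain, whose *lineages* are disjoint subsets of $\{1,\dots,k\}$.

- The lineage $\{a\}$ is born at time $t_a$.
- Each pair of living lineages merges at rate $2$.
- Each living lineage dies at rate $\theta$.

We write $\Pi_\theta(t_1,\dots,t_k)$ for the partition formed by the dead lineages once all have died.

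This is Kingman's coalescent with mutation, run at twice the usual speed. When all the $t_a$ are equal, $\Pi_\theta$ has the law (1.1); see [11].

**Theorem 4.2.** *Let $W\to\infty$ and $n=n(W)$. Let $x_1<\dots<x_k$ be sites in $[W^{1.1},n-W^{1.1}]$ with $(x_a-x_1)/L\to t_a<\infty$. Then the partition that the cycles of $\pi$ induce on $x_1,\dots,x_k$ converges in distribution to $\Pi_\theta(t_1,\dots,t_k)$.*

We can restate the theorem in terms of a measure-valued process. Let $(\nu_s)_{s\in\mathbb R}$ be the stationary Fleming–Viot process on $[0,1]$ with pairwise resampling rate $2$ and with mutation to a uniform type at rate $\theta$. Its moment duality with the coalescent (see [7]) states that
$$
\mathbb E\prod_{a=1}^k\nu_{-t_a}(f_a)=\mathbb E\prod_{B\in\Pi_\theta(t_1,\dots,t_k)}\int_0^1\prod_{a\in B}f_a(u)\,du\tag{4.1}
$$
for bounded measurable functions $f_a$.

**Corollary 4.3.** *Give the cycles independent labels $u_{\mathcal C}$, uniform on $[0,1]$. If $\min(x_0,n-x_0)/W^2\to\infty$, then*
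$$
M_W=\frac1L\sum_{x=1}^n\delta_{((x-x_0)/L,\;u_{\mathcal C(x)})}\ \xrightarrow{\ d\ }\ dt\,\nu_{-t}(du)
$$
*in the vague topology on $\mathbb R\times[0,1]$.*

*Proof.* Let $f$ be continuous with compact support. Expand $\mathbb E[M_W(f)^k]$ as a sum over $k$ sites and integrate over the labels. Terms with repeated sites are negligible. Theorem 4.2, bounded convergence and (4.1) show that this moment converges to the $k$-th moment of $\int\nu_{-t}(f(t,\cdot))\,dt$. The variables $M_W(f)$ are uniformly bounded, so their moments determine the limit. ∎

*Proof of Theorem 4.2.* Consider the blocks from the second one before the block of $x_1$ to the second one after the block of $x_k$. There are $O(W^{0.99})$ of them. By Proposition 2.6, they are all good with probability $1-o(1)$.

With probability $1-o(1)$, the sites $x_1,\dots,x_k$ are also free, and so they are carried by distinct edges. We condition on $\mathcal G$, assuming both properties.

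Now fix the pairings from left to right, one block at a time. By Lemma 2.2(1), the remaining pairing has law $\mathbf P_{G^t}$ when we reach the left endpoint $t$ of a block. Mark the edges of $G^t$ that carry some $x_a$, and associate with each of them the set of indices it carries. These sets are the lineages. A lineage dies when its circuit closes.

Call a block *exceptional* if it contains some $x_a$ or is adjacent to a block that does. There are at most $3k$ exceptional blocks. By Proposition 3.3(1), with probability $1-o(1)$ no merging or closing takes place in any of them.

Let $Q=(t,t+\ell]$ be any other block in our range. By (G1), the edge carrying a site $x_a$ to the right of $Q$ has both ends to the right of $Q$, so it is not affected. A marked edge carrying a site to the left of $Q$ has both ends in $(t,t+\Delta]$. We call these marked edges *active*.

By Proposition 3.3, the following transition probabilities hold conditionally on everything revealed so far.

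- Two given active edges $e,f$ merge, through $A(e,f)$ or $A(f,e)$, with probability $(2+o(1))\ell/L$.
- A given active edge closes with probability $(\theta+o(1))\ell/L$.
- Any other change has probability $o(\ell/L)$.

Up to errors $o(\ell/L)$, these are the transition probabilities of the chain of Definition 4.1 over a time $\ell/L$. The state space is finite and there are $O(L/\ell)$ steps. Coupling the two chains step by step shows that the state of the lineages at the left endpoint of the last block converges in law to the state of that chain at time $t_k$.

At this point, the living lineages are distinct edges whose heads lie within distance $\Delta$ of that endpoint. By Lemma 3.1, the circuits induce on them the partition (1.1), up to an error $o(1)$. This is also the law obtained by running the chain of Definition 4.1 from time $t_k$ until all lineages have died. ∎

## 5. The localization length

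We now show that the localization length is $L/\theta$.

**Theorem 5.1.** *For each $\delta>0$ there is $W_0=W_0(p,\theta,\delta)$ such that, for all $W\ge W_0$, $n\ge1$, $1\le x\le n$ and $r\ge0$,*
$$
\mathbb P\Big[\max_{y\in\mathcal C(x)}|y-x|>r\Big]\le4\,e^{-(1-\delta)\theta r/L}.
$$
*Moreover, if $W\to\infty$, $x\ge W^{1.1}$ and $(n-x)/W^2\to\infty$, then $(\max\mathcal C(x)-x)/L$ converges in distribution to an exponential variable with parameter $\theta$.*

*Proof.* By reflection, it suffices to bound $\mathbb P[\max\mathcal C(x)>x+r]$ by $2e^{-(1-\delta)\theta r/L}$. We may assume that $\delta<1$, $r\ge L/(2\theta)$ and $x+r<n$, since the bound is trivial otherwise.

There are $M=(1+o(1))r/\ell$ blocks with $Q^3\subset[x,x+r]$. By Proposition 2.6, the probability that at least $\delta M/2$ of them are bad is at most
$$
2^MW^{-\delta M}\le e^{-M}\le e^{-\theta r/L}.
$$
Condition on $\mathcal G$, assuming that fewer than $\delta M/2$ are bad.

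If $\mathcal C(x)$ has no free site, then (G1) for any one of the good blocks gives $\max\mathcal C(x)\le x+r$. Otherwise, mark the edge carrying $x$ and fix the pairings from left to right.

Let $Q=(t,t+\ell]$ be one of the good blocks. By (G1), the edge of $G$ carrying $x$ has both ends to the left of $Q$. So either its circuit has already closed when we reach $t$, or it belongs to an edge of $G^t$ with both ends in $(t,t+\Delta]$. In the second case, Proposition 3.3(2) shows that it closes in $Q$ with conditional probability $(1+o(1))\theta\ell/L$.

If the circuit closes in $Q$ or earlier, all its vertices are at most $t+\ell$. Then (G1) gives $\max\mathcal C(x)\le t+\ell+\Delta\le x+r$. The conditional probability that $\max\mathcal C(x)>x+r$ is therefore at most
$$
\big(1-(1+o(1))\theta\ell/L\big)^{(1-\delta/2)M}\le e^{-(1-\delta)\theta r/L}.
$$
This proves the first statement.

For the second, fix $\tau>0$. With probability $1-o(1)$, all blocks from just before $x$ to just after $x+\tau L$ are good and $x$ is free. As in the proof of Theorem 4.2, the lineage of $x$ is alive at a block endpoint $t=x+\tau L+O(\ell)$ with probability $e^{-\theta\tau}+o(1)$. If it is alive, then $\max\mathcal C(x)>t$. If it is dead, then $\max\mathcal C(x)\le t+\Delta$. ∎

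**Remark:** The second statement shows that the constant $\theta/L$ in the first cannot be increased.

## 6. Some examples

### 6.1. Two points

For $k=2$, the first lineage survives until the second is born with probability $e^{-\theta t}$, where $t=t_2-t_1$. The two then merge before either dies with probability $2/(2+2\theta)$. This gives (1.3).

Suppose that $\min(x,n-x)/W^2\to\infty$. Sum (1.3) over $y$, using Theorem 5.1 for dominated convergence. We obtain
$$
\mathbb E|\mathcal C(x)|\sim\frac{2L}{\theta(1+\theta)} .
$$

### 6.2. The longest cycles

Let $\lambda_1\ge\lambda_2\ge\dots$ be the cycle lengths. Suppose that $n\ge W^{1.2}$ and $n/L\to T\in[0,\infty)$.

Apply Theorem 4.2 to $k$ independent uniform sites. The induced partition converges to the partition of Definition 4.1 with $k$ independent birth times, uniform on $[0,T]$. As $k$ varies, these limits define an exchangeable partition of $\mathbb N$. By Kingman's continuity theorem [13, Chapter 2], $(\lambda_i/n)_{i\ge1}$ converges in distribution, in the product topology, to the ordered block frequencies of this partition.

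For $T=0$ the limit is $\mathrm{PD}(\theta)$. For $T>0$, formula (1.3) gives
$$
\mathbb E\sum_i\Big(\frac{\lambda_i}n\Big)^2\longrightarrow\frac{2\,(\theta T-1+e^{-\theta T})}{(1+\theta)\,\theta^2T^2}.
$$
If instead $W\to\infty$ and $n/W^2\to\infty$, Theorem 5.1 bounds the left side by $CL/n$, so $\lambda_1/n\to0$ in probability.

### 6.3. Gaussian weights

The case $p=2$, $\theta=1$ is Feynman's lattice model of the Bose gas. Here $L=W^2/4$. For $x\ne y$ in the bulk and $|x-y|=O(W^2)$,
$$
\mathbb P[y\in\mathcal C(x)]\sim\tfrac12\,e^{-4|x-y|/W^2},\qquad\mathbb E|\mathcal C(x)|\sim\frac{W^2}4 .
$$

## References

[1] R. Arratia, A. D. Barbour and S. Tavaré, *Logarithmic Combinatorial Structures: a Probabilistic Approach*, EMS, 2003.

[2] V. Betz and D. Ueltschi, Spatial random permutations and Poisson–Dirichlet law of cycle lengths, *Electron. J. Probab.* 16 (2011).

[3] M. Biskup and T. Richthammer, Gibbs measures on permutations over one-dimensional discrete point sets, *Ann. Appl. Probab.* 25 (2015).

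[4] R. Drogin and F. Hernández, Exponential localization of spatial random permutations in one dimension, arXiv:2603.01242 (2026).

[5] R. G. Edwards and A. D. Sokal, Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm, *Phys. Rev. D* 38 (1988).

[6] D. Elboim and R. Peled, Limit distributions for Euclidean random permutations, *Comm. Math. Phys.* 369 (2019).

[7] S. N. Ethier and T. G. Kurtz, Fleming–Viot processes in population genetics, *SIAM J. Control Optim.* 31 (1993).

[8] W. J. Ewens, The sampling theory of selectively neutral alleles, *Theoret. Population Biol.* 3 (1972).

[9] Y. V. Fyodorov and S. Muirhead, The band structure of a model of spatial random permutation, *Probab. Theory Related Fields* 179 (2021).

[10] A. Gladkich and R. Peled, On the cycle structure of Mallows permutations, *Ann. Probab.* 46 (2018).

[11] J. F. C. Kingman, On the genealogy of large populations, *J. Appl. Probab.* 19A (1982).

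[12] A. Nikeghbali and D. Zeindler, The generalized weighted probability measure on the symmetric group and the asymptotic behavior of the cycles, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).

[13] J. Pitman, *Combinatorial Stochastic Processes*, Lecture Notes in Mathematics 1875, Springer, 2006.

[14] J. Warren and M. Yor, The Brownian burglar: conditioning Brownian motion by its local time process, *Séminaire de Probabilités XXXII*, Springer, 1998.

[15] C. Zhong, Cycle structure of Mallows permutation model with the $L^1$ distance, preprint (2023).
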